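# Effective boundedness of stable surfaces and the tower growth of the Cartier index

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit bound for the Cartier index of a stable surface in terms of $K^2$. The bound is a tower of exponentials whose height is linear in $K^2$. We show that this is the true order of growth, even for surfaces with cyclic quotient singularities. The number of connected components of the KSBA moduli space is also at least a tower of linear height. Degenerations of surfaces of general type behave much better: their singularities of large index have resolution chains of length at most linear in $K^2$. This includes rational and non-normal degenerations.

## 1. Introduction

We work over $\mathbb C$. A *stable surface* is a connected projective surface $X$ with semi-log-canonical singularities and ample $K_X$. Its *index* $I(X)$ is the least positive integer $I$ such that $IK_X$ is Cartier.

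To describe the boundary of the moduli space of surfaces of general type, one must control this index. Alexeev and Pardini [AP] compute it for the non-normal abelian covers that arise in their compactifications. In general, Alexeev's theorem [Al] says that $I(X)$ is bounded once $K_X^2$ is fixed, but the proofs [Al, AM, HK] give no explicit bound. Making this finiteness explicit is a problem posed by Kollár (see [RU, §1]).

To my knowledge, the explicit bounds available for arbitrary $K^2$ all concern T-singularities.

- Y. Lee [Le] gave a quartic bound for the length of a single Wahl chain when the resolution is of general type.
- Rana and Urzúa [RU] gave optimal linear bounds for one T-singularity on a non-rational surface.
- Evans and Smith [ES] gave a linear bound for Wahl chains when $p_g>0$.
- Figueroa, Rana and Urzúa [FRU] treated several T-singularities on non-rational surfaces.

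Even for T-singularities, the rational case is listed as open in [ReU, §3] and [FRU, §1].

Put $\operatorname{tow}_0(x)=x$ and $\operatorname{tow}_{k+1}(x)=2^{\operatorname{tow}_k(x)}$.

**Theorem A.** *Let $v>0$ be a rational number with denominator $q$. Put $h=\lceil 10^{10}(v+1)\rceil$ and $\Theta=\operatorname{tow}_h(q)$. If $X$ is a stable surface with $v\le K_X^2\le v+1/\Theta$, then*
$$K_X^2=v\qquad\text{and}\qquad I(X)\le\Theta .$$

Since $5I(X)K_X$ is very ample [LR], this makes the boundedness of stable surfaces effective. It also makes the descending chain condition for their volumes effective. The tower cannot be avoided.

**Theorem B.** *Let $k\ge1$ and $v\ge216k+5000$ be integers. There are at least $\operatorname{tow}_k(1)$ normal stable surfaces with $K^2=v$ and the same $\chi(\mathcal O)$ such that:*

1. *each has only cyclic quotient singularities, and has at least $\operatorname{tow}_{k-1}(1)$ of them;*
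2. *each has index greater than $\operatorname{tow}_k(1)$;*
3. *no two lie in the same connected component of the KSBA moduli space.*

Thus, for large integers $v$, the maximal index $I_{\max}(v)$ of a stable surface with $K^2=v$ satisfies
$$\operatorname{tow}_{\lfloor (v-5000)/216\rfloor}(1)\ <\ I_{\max}(v)\ \le\ \operatorname{tow}_{10^{10}(v+1)}(1).$$
No fixed number of exponentials bounds the index or the number of connected components. By comparison, the number of components of the Gieseker moduli space is at most exponential in a polynomial in $K^2$ [Ca].

Call $X$ *locally smoothable* if each of its germs has a one-parameter $\mathbb Q$-Gorenstein deformation whose general fibre has at worst Du Val singularities. Every stable limit of canonical models is locally smoothable. By [KSB], apart from points of universally bounded index, such a surface has only the following singularities, where $r\ge2$ and $\gcd(a,r)=1$:
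$$\text{(T)}\quad \tfrac1{dr^2}(1,dra-1),\qquad\qquad \text{(O)}\quad (xy=0)\subset\tfrac1r(1,-1,a).$$
We call these points *special*. They have index $r$. The *length* $\ell(x)$ of a special point is the number of exceptional curves over it on the minimal resolution of the normalization.

**Theorem C.** *Let $X$ be a locally smoothable stable surface. Every special point $x\in X$ satisfies*
$$\log_2 r\ \le\ \ell(x)\ \le\ 2\cdot10^{11}(K_X^2+1).$$
*Moreover $\log_2 I(X)\le10^{21}(K_X^2+1)^2$.*

There is no assumption on normality, rationality or the number of singular points. Linear growth of the length does occur, for example on the degenerations of Horikawa surfaces in [LP]. Our constants are not optimized, and those of [RU, ES, FRU] are much better where they apply.

**Method.** The idea of presenting a stable surface as a toroidal modification of a bounded pair comes from [Al, AM]; see also [HMX]. We prove a version in which the bounded pair has size linear in $K^2$. Theorem A then follows from an argument modelled on the classical bound for denominators of Egyptian fractions.

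Toroidal extractions over nodes were used in [AL, Sh] to produce accumulation points of volumes. For Theorem B we choose them so that their contributions to the volume telescope exactly. For Theorem C we use the monotonicity of discrepancies along strings of singularities, which is related to the analysis in [FRU, §2].

## 2. A model of linear size

We write $D\preceq D'$ if $D'-D$ is pseudo-effective. We use two standard properties of the Zariski decomposition of a pseudo-effective divisor $D$. Its negative part is the smallest effective $N$ with $D-N$ nef, and $\operatorname{vol}(D)\ge D^2$. On a disconnected surface, volumes are summed over the components.

Let $X$ be a stable surface, $\bar X$ its normalization and $\Delta\subset\bar X$ the conductor. By the classification of log canonical germs [KM, §4.1], the exceptional curves and the strict transform of $\Delta$ form a nodal curve on the minimal resolution of $\bar X$. Blow up the nodes of its irreducible components. We obtain $f:Y\to\bar X$ such that
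$$B_Y=f_*^{-1}\Delta+\operatorname{Exc}(f)$$
has simple normal crossings (snc). Write
$$P=f^*(K_{\bar X}+\Delta)=K_Y+B_Y-\sum_{e\subset B_Y}\alpha_e\,e .$$
The log discrepancies satisfy $0\le\alpha_e\le1$. We put $\alpha_C=1$ for curves $C\not\subset B_Y$. The divisor $P$ is the positive part of $K_Y+B_Y$, and $P^2=K_X^2$. A curve has $P$-degree zero exactly when it is $f$-exceptional.

**Lemma 2.1.** *Work on one connected component of $Y$, and let $v=P^2$ there. There is a nef integral divisor $H$ such that $|H|$ defines a generically finite map and*
$$H\preceq c\,(K_Y+B_Y)\quad\text{for some } c \text{ with } c\sqrt v\le25+10\sqrt v .$$

*Proof.* Let $m=\lceil5/\sqrt v\rceil$, and let $y\notin B_Y$ be a very general point. By [EL], an irreducible curve $C$ of multiplicity $\mu\ge1$ at $y$ has $C^2\ge\mu(\mu-1)$. If $C^2>0$, then $C^2\ge\mu^2/2$, and the Hodge index theorem gives $mP\cdot C>\frac72\mu$. Otherwise $C^2=0$ and $\mu=1$.

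We construct a nef and big $\mathbb Q$-divisor $M$ with $M\cdot C\ge\frac72\mu$ for all such $C$. If $mP$ has this property, take $M=mP$.

Otherwise there is a curve $F$ through $y$ with $F^2=0$ and $mP\cdot F<\frac72$. Then $mP-\frac72F$ has positive square and positive $P$-degree, so it is big. Let $K_Y+B_Y+3F=P'+N'$ be the Zariski decomposition. We have $N'\le\sum\alpha_ee\le B_Y$. A component $e$ of $N'$ has $e^2<0$, so
$$0=P'\cdot e\ge(K_Y+e)\cdot e+3F\cdot e\ge-2+3F\cdot e.$$
Hence $N'\cdot F=0$. Take $M=mP+4P'$, and let $C\ni y$ have $C^2=0$.

- If $C\cdot F\ge1$, then $mP\cdot C\ge\frac72$.
- If $C\cdot F=0$, then $C$ is numerically proportional to $F$. So $P'\cdot C=(K_Y+B_Y)\cdot C$, which is a positive integer.

In either construction, the fractional part of $M$ is supported on $B_Y$, and the Seshadri constant of $M$ at $y$ exceeds $3$. By Kawamata–Viehweg vanishing on the blow-up of $y$, the system $|K_Y+\lceil M\rceil|$ generates $1$-jets at $y$. Let $H$ be its moving part. In the second construction,
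$$H\preceq(m+5)(K_Y+B_Y)+12F\preceq(5m+5)(K_Y+B_Y).$$
The last bound also holds in the first construction. Take $c=5m+5$. ∎

**Proposition 2.2.** *There are an integer $n$ with $10^6\le n\le10^9(K_X^2+1)$ and a birational morphism $g:Y\to Z$ to a smooth projective surface such that $B=g_*B_Y$ is snc and*
$$\#\{\text{components of }B\}\le n,\qquad \#\{\text{nodes of }B\}\le n,\qquad \sum_{e\subset B}\max(0,-e^2)\le n .$$

*Proof.* We prove the three bounds with $2\cdot10^6(v+1)$ on a component of volume $v$. This suffices. If $\bar X$ has several components, then each has nonzero reduced boundary, and so has volume at least $1/462$ by [LS, Theorem 1.4]. There are then at most $462K_X^2$ components.

Take $H$ from Lemma 2.1. Then
$$V:=\operatorname{vol}(3K_Y+B_Y+10H)\le(250+103\sqrt v)^2\le73109\,(v+1).$$

*Step 1.* Successively contract $(-1)$-curves of $H$-degree zero, to obtain $Y\to Z_0$. The divisor $H$ descends, and $G=K_{Z_0}+3H$ is nef by the cone theorem. We also write $G$ and $H$ for their pullbacks.

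If $p_g>0$, then $|G|$ defines a generically finite map, so $h^0(G)\le G^2+2$. In any case $p_g\le G^2+2$. By Noether's formula, the Picard number $\rho_0$ of $Z_0$ satisfies
$$\rho_0\le10+10p_g-(G-3H)^2\le(3G+H)^2+20. \tag{2.1}$$

*Step 2.* As long as the image of $B_Y$ has a point of multiplicity at least $4$, blow up that point. Since $B_Y$ is snc, $Y$ dominates each of these blow-ups. After $k$ steps we reach $Z_1$, on which the image $D$ of $B_Y$ has multiplicity at most $3$ everywhere.

Write $K_{Z_1}=G-3H+\mathcal E$, where $\mathcal E$ is the sum of the total transforms of the $k$ exceptional curves. Then $\mathcal E^2=-k$. A blow-up at a point of multiplicity $\mu$ contributes $\mu$ or $\mu-1$ to $\mathcal E\cdot D$, so $\mathcal E\cdot D\ge3k$. Put
$$A=3K_{Z_1}+D+10H=(3G+H)+3\mathcal E+D .$$
All multiplicities of $D$, including infinitely near ones, are at most $3$. So the pullback of $A$ to $Y$ is at most $3K_Y+B_Y+10H$. Hence $A^2\le V$ and $(3G+H)^2\le V$. Expanding gives
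$$A^2=(3G+H)^2+(K_{Z_1}+D)\cdot D+5G\cdot D+5H\cdot D+5\mathcal E\cdot D-9k .$$

Let $\delta$ be the total delta invariant of $D$. The curve $D$ has at most $H\cdot D+\rho_0+k$ components, because its $H$-trivial components form a negative definite configuration. Therefore
$$(K_{Z_1}+D)\cdot D\ge2\delta-2(H\cdot D+\rho_0+k).$$
Put $U=2V+40$. Using (2.1) and $\mathcal E\cdot D\ge3k$, we obtain
$$2\delta+5G\cdot D+3H\cdot D+\mathcal E\cdot D+k\le U,\qquad 2\rho_0\le U. \tag{2.2}$$

*Step 3.* The curve $D$ has an embedded snc resolution with at most $3\delta$ blow-ups. Indeed, at most $\delta$ blow-ups make its strict transform smooth. That transform then meets the reduced exceptional divisor with total multiplicity at most $2\delta$, so $2\delta$ further blow-ups suffice.

Obtain $Z$ from $Z_1$ by repeatedly blowing up points where the image of $B_Y$ is not snc. Both $Y$ and the embedded resolution dominate $Z$. So there are at most $3\delta$ such blow-ups. Each is at a point where the boundary has multiplicity at most $5$, and each raises the delta invariant of the boundary by at most $1$.

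Thus $B$ has at most $4\delta\le2U$ nodes and at most $H\cdot D+\rho_0+k+3\delta\le2U$ components.

For a component $e$ we have $-e^2\le2+K_Z\cdot e$. Moreover, $K_Z\cdot e$ is at most $G\cdot e$ plus the sum of the multiplicities of $e$ at the centres blown up in $Z\to Z_0$. Hence
$$\sum_e\max(0,-e^2)\le4U+G\cdot D+(\mathcal E\cdot D+k)+15\delta\le12U<2\cdot10^6(v+1).\qquad∎$$

Fix $g$ and $n$ as in the proposition. At a node $(xy=0)$ of $B$, a primitive vector $w=(a,b)$ with $a,b\ge1$ defines a *toric divisor* $E_w$. Its valuation takes the value $ai+bj$ on $x^iy^j$. The two branches of $B$ correspond to $(1,0)$ and $(0,1)$.

Let $S$ be the set of $g$-exceptional curves not contained in $B_Y$.

**Proposition 2.3.**

1. *Every $g$-exceptional curve is a toric divisor over a node of $B$. Those not in $S$ are $f$-exceptional. Every $g$-exceptional $(-1)$-curve is in $S$.*
2. *At a node, let $\psi$ be the function on $\mathbb R^2_{\ge0}$ that is linear on each cone of the fan of $g$ and takes the values $\alpha_C$ on the primitive ray generators. Then $\psi$ is concave, and it bends exactly along the rays in $S$.*
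3. *The vectors in $S$ over one node are pairwise incomparable in the coordinatewise order.*

*Proof.* An $f$-exceptional $(-1)$-curve meets some component of $B_Y$ twice. Contracting it makes that component singular, which is incompatible with $Z$ being smooth and $B$ being snc. So every $g$-exceptional $(-1)$-curve has positive $P$-degree.

By the negativity lemma, $g^*g_*P-P$ therefore has positive coefficient along every $g$-exceptional curve $E$. Since $g_*P\le K_Z+B$, the log discrepancy $a_E$ of $E$ for $(Z,B)$ satisfies $a_E<\alpha_E\le1$. It is a nonnegative integer, so $a_E=0$ and $E$ is toric. Also $\alpha_E>0$, so $E$ is not a component of $\Delta$. This proves (1).

For consecutive rays $u^-,u,u^+$ of the fan,
$$P\cdot E_u=\psi(u^-+u^+)-\psi(u^-)-\psi(u^+).$$
This proves (2). Finally, suppose that $w,w'\in S$ and $w'=w+u$ with $0\ne u\ge0$. Then (2) gives $1=\psi(w')>\psi(w)+\psi(u)\ge1$, which is absurd. ∎

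**Lemma 2.4.** *If $JP$ is an integral divisor, then $4JK_X$ is Cartier.*

*Proof.* The non-rational singularities of $\bar X$ are Gorenstein and lie off $\Delta$. On a resolution of a rational singularity, a line bundle of degree zero on all exceptional curves is trivial near them. So $J(K_{\bar X}+\Delta)$ is Cartier.

Work near the preimage of a point of $X$. Let $\tau$ be the gluing involution of the normalization $\Delta^\nu$. It preserves the different. Choose a generator $\sigma$ of $\mathcal O(2J(K_{\bar X}+\Delta))$.

At a point where the different has coefficient one, $\operatorname{Res}\sigma=(c+O(z))(dz/z)^{2J}$. The two branches at a node of $\Delta$ give the same $c$, because the exponent is even. Multiplying $\sigma$ by a unit, we may assume that every such $c$ equals $1$.

Then $\tau^*\!\operatorname{Res}\sigma/\operatorname{Res}\sigma$ is a unit on $\Delta^\nu$ that equals $1$ over the nodes. So it is the restriction of a unit $u$ on $\bar X$. The generator $u\sigma^2$ has $\tau$-invariant residue, and hence descends to a section of $\omega_X^{[4J]}$ by [K1, Proposition 5.8]. This section generates in codimension one, and therefore everywhere by the $S_2$ property. ∎

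## 3. Proof of Theorem A

Write $|w|=\max(a,b)$ for $w=(a,b)$. Order $S=\{w_1,\dots,w_s\}$ so that $|w_1|\le\dots\le|w_s|$.

For $0\le j\le s$, let $\pi_j:W_j\to Z$ be the toroidal morphism extracting exactly $w_1,\dots,w_j$. Let $B_j$ be the strict transform of $B$, and put
$$L_j=K_{W_j}+B_j=\pi_j^*(K_Z+B)-\sum_{i\le j}E_{w_i},\qquad V_j=\operatorname{vol}(L_j).$$
The pushforward of $P$ to $W_j$ is the nef divisor $P_j=L_j-\sum_{e\subset B_j}\alpha_ee$. So the negative part of $L_j$ is supported on $B_j$.

If $j<s$, then $Y\to W_j$ contracts a curve of positive $P$-degree. Therefore
$$V_j\ge P_j^2>K_X^2\qquad(j<s).\tag{3.1}$$
If $j=s$, then $f$ factors through $W_s$. In this case $P_s$ is the positive part of $L_s$, it pulls back to $P$, and $V_s=K_X^2$.

Let $J_j$ be the Cartier index of the positive part of $L_j$. Since $V_j$ is the intersection of this positive part with the Weil divisor $L_j$, we have $J_jV_j\in\mathbb Z$.

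**Lemma 3.1.** *If $N\ge2n$ and $|w_i|\le N$ for all $i\le j$, then $J_j\le N^{4j+n(4j+2)}$.*

*Proof.* The surface $W_j$ has at most $2j$ singular points, each a cyclic quotient of order at most $N^2$. The product $d\le N^{4j}$ of these orders makes every Weil divisor Cartier.

Each node lowers the self-intersection of a branch by at most $N$. So every component $e$ of $B_j$ has $-e^2\le2nN$.

Let $e_1,\dots,e_l$, with $l\le n$, be the components of the negative part. The matrix $(-d\,e_i\cdot e_{i'})$ is integral and positive definite. By Hadamard's inequality, its determinant $D$ is at most $(2nNd)^n$. By Cramer's rule, $D$ times the negative part is integral. Thus $J_j\le dD$. ∎

**Lemma 3.2.** *For $j<s$ we have $V_j-K_X^2\le4n/|w_{j+1}|$.*

*Proof.* The space $H^0(mL_j)$ consists of the sections of $m(K_Z+B)$ with valuation at least $m$ at each of $w_1,\dots,w_j$. To lie in $H^0(mL_s)$, such a section must also have zero Taylor coefficient at each monomial $x^\mu y^\nu$ with $a\mu+b\nu<m$ for some later vector $(a,b)$ at that node.

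These monomials satisfy $\mu,\nu<m$ and $\min(\mu,\nu)<m/|w_{j+1}|$. Hence
$$h^0(mL_j)-h^0(mL_s)\le2nm\left(\frac m{|w_{j+1}|}+1\right).$$
Divide by $m^2/2$ and let $m\to\infty$. ∎

Now let $X$ be as in Theorem A. Then $K_X^2\le v+1$, so $4n\le h$. Let $\sigma$ be the least $j$ such that
$$j=s\qquad\text{or}\qquad K_X^2-v>\frac1{2qJ_j}.$$

For $j<\sigma$, (3.1) gives $V_j>v$, and hence $V_j-v\ge1/(qJ_j)$. So $V_j-K_X^2\ge1/(2qJ_j)$. Lemma 3.2 then gives
$$|w_{j+1}|\le8nqJ_j\qquad(j<\sigma).$$

Put $N_0=8nq$, $N_j=\max(N_0,|w_j|)$ for $1\le j\le\sigma$, and $N_{\sigma+1}=\max(N_\sigma,8nqJ_\sigma)$. By Lemma 3.1, $N_{j+1}\le N_j^{8n(j+1)}$ for $0\le j\le\sigma$. Therefore
$$N_j\le N_0^{(8nj)^j}\qquad(1\le j\le\sigma+1).\tag{3.2}$$

It remains to control the number of steps. Let $j_1<\dots<j_l$ be the indices $j\le\sigma$ for which $w_j$ lies over a node not used by any earlier vector. Then $l\le n$. Put $j_0=0$ and $j_{l+1}=\sigma+1$.

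An antichain in $\mathbb Z_{>0}^2$ containing $(a,b)$ has at most $a+b-1$ elements. By Proposition 2.3(3), it follows that $j_{i+1}\le2nN_{j_i}$ for $0\le i\le l$. Write $M=N_{j_i}\ge8n$. Then (3.2) gives
$$N_{j_{i+1}}\le M^{M^{3M^2}}\le\operatorname{tow}_3(M).$$
Consequently
$$8nqJ_\sigma\le N_{\sigma+1}\le\operatorname{tow}_{3n+3}(8nq)\le\operatorname{tow}_{4n}(q)\le\Theta .$$

In particular $K_X^2-v\le1/\Theta<1/(2qJ_\sigma)$, which forces $\sigma=s$. Now $K_X^2-v$ is a nonnegative multiple of $1/(qJ_s)$ and is smaller than $1/(qJ_s)$. So $K_X^2=v$. Lemma 2.4 gives $I(X)\le4J_s\le\Theta$. ∎

## 4. Proof of Theorem B

This section does not use Sections 2 and 3, apart from the notation for toric divisors.

### 4.1. Two modifications of a node

Consider primitive vectors $w_i=(a_i,b_i)$, for $0\le i\le r$ with $r\ge1$, such that
$$a_0>\dots>a_r=1,\qquad 1=b_0<\dots<b_r.$$
Extract the toric divisors $E_i=E_{w_i}$ over a node, and put $E=\sum E_i$.

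Because $b_0=a_r=1$, the strict transforms of the two branches lie in the smooth locus. They meet $E_0$ and $E_r$ transversally, and their self-intersections drop by $a_0$ and $b_r$ respectively. Set
$$y_i=\frac{a_i-a_{i+1}}{a_ib_{i+1}-a_{i+1}b_i}\quad(0\le i<r),\qquad y_{-1}=1,\qquad y_r=0 .$$
We have $E_i\cdot E_{i+1}=1/(a_ib_{i+1}-a_{i+1}b_i)$, and the pullback of the first branch has degree zero on each $E_i$. It follows that
$$\ell_i:=-E\cdot E_i=\frac{y_{i-1}-y_i}{a_i},\qquad \lambda:=-E^2=\frac1{a_0}+\sum_{i=0}^{r-1}y_i\Big(\frac1{a_{i+1}}-\frac1{a_i}\Big).$$

**Type $U(N)$, for $N\ge3$.** Take the vectors $(N-1,1)$ and $(1,N-1)$. Then $\ell_0=\ell_1=1/N$ and $\lambda=2/N$. The linear form equal to $1$ on both vectors is $(a+b)/N$, so the point $E_0\cap E_1$ has index $N$.

**Type $W(x)$, for $x=2^r$.** Take
$$a_i=\frac{x}{2^i},\qquad b_i=1+\sum_{j=0}^{i-1}\frac{x^{2^j}}{2^{\,i-j}}\qquad(0\le i\le r).$$
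Each summand in $b_i$ is an integer multiple of $a_i$, so $w_i$ is primitive. We have $2b_{i+1}-b_i=x^{2^i}+1$. By induction $b_i\le x^{2^i}$, so the $b_i$ increase strictly. Moreover $y_i=1/(x^{2^i}+1)$ for $0\le i<r$.

Applying the identity $\frac1{z+1}=\frac1{z-1}-\frac2{z^2-1}$ repeatedly gives
$$\lambda=\frac1x+\frac1x\sum_{i=0}^{r-1}\frac{2^i}{x^{2^i}+1}=\frac1{x-1}-\frac1{x^x-1}.\tag{4.1}$$
So a single node passes from $x$ to $x^x$. This is the source of the tower.

In type $W(x)$, the $y_i$ decrease strictly, $\ell_0=1/(a_0+1)$, and $\ell_r=1/(2b_r-b_{r-1})$. Both types therefore satisfy
$$\ell_i>0\ \text{ for all }i,\qquad \ell_0>\frac1{2(a_0+1)},\qquad \ell_r>\frac1{2(b_r+1)}.\tag{4.2}$$

### 4.2. The global construction

On $\mathbb P^1\times\mathbb P^1$, consider the pencil spanned by a general curve of bidegree $(4,4)$ and a grid of four horizontal and four vertical lines. Make a base change $\mathbb P^1\to\mathbb P^1$ of degree $d\ge3$, branched only at smooth fibres.

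The result is a smooth hypersurface $Z\subset(\mathbb P^1)^3$ of tridegree $(4,4,d)$. Its canonical class $K_Z=\mathcal O(2,2,d-2)$ is very ample.

Let $B$ be the sum of the $d$ fibres lying over the grid. Each has $16$ nodes and eight components of self-intersection $-4$. Since $K_Z+B=\mathcal O(2,2,2d-2)$,
$$(K_Z+B)^2=72d-64 .$$

Assign a type $U(N)$ or $W(x)$ to each of these fibres. Perform that modification at all $16$ of its nodes, with the horizontal line as first branch. Call the result $\pi:Z'\to Z$.

The strict transform $B'$ is a disjoint union of smooth rational curves $C$ in the smooth locus of $Z'$. The number $n_C=-C^2$ equals $4(a_0+1)$ for a horizontal line and $4(b_r+1)$ for a vertical line.

Contract $B'$. By Artin's criterion we obtain a projective surface $X$, and its singularities are cyclic quotients. The pullback of $K_X$ to $Z'$ is
$$L=K_{Z'}+B'-\sum_C\frac2{n_C}C=\pi^*K_Z+\sum_{w=(a,b)}(a+b-1)E_w+\sum_C\Big(1-\frac2{n_C}\Big)C .$$
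By (4.2), $L$ is positive on every $E_w$. By the second expression, it is positive on every curve other than the $E_w$ and the components of $B'$. It is also big. So $K_X$ is ample by the Nakai–Moishezon criterion.

We have $\chi(\mathcal O_X)=\chi(\mathcal O_Z)$ and
$$K_X^2=72d-64-\sum_{\text{fibres}}\kappa,\qquad \kappa=16\lambda-\frac4{a_0+1}-\frac4{b_r+1}.$$
Call $\kappa$ the *cost* of the fibre. A fibre of type $U(N)$ costs $24/N$.

### 4.3. Making the volume an integer

By (4.1), three fibres of types $W(x)$, $U(6(x+1))$ and $U(6(b_r+1))$ together cost
$$\frac{16}{x-1}-\frac{16}{x^x-1}.$$
Put $x_0=2$ and $x_{j+1}=x_j^{x_j}$, so that $x_j\ge\operatorname{tow}_{j+1}(1)$. Use one such triple for each of $x_0,\dots,x_{k-1}$. With $M=x_k-1$, the total cost is $16-16/M$.

Choose a positive divisor $e$ of $M$. Add two *closing fibres* $F_1,F_2$ of types $U(N_1),U(N_2)$, where
$$N_1=\tfrac32(M+e),\qquad N_2=\tfrac32(M+M^2/e).$$
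These are integers because $M$ is odd. The two fibres cost exactly $16/M$.

Finally, add $\beta_1$ fibres of type $U(24)$ and $\beta_2$ fibres of type $U(12)$. Then $d=3k+2+\beta_1+\beta_2$, and the resulting surface $X_e$ has
$$K_{X_e}^2=216k+64+71\beta_1+70\beta_2 .$$
Every integer at least $4830$ has the form $71\beta_1+70\beta_2$ with $\beta_1,\beta_2\ge0$. So we can arrange $K^2_{X_e}=v$, with $\beta_1$, $\beta_2$ and $Z$ independent of $e$.

The index of $X_e$ is at least $N_2\ge3M>\operatorname{tow}_k(1)$. The fibre of type $W(x_{k-1})$ contributes at least $\log_2x_{k-1}\ge\operatorname{tow}_{k-1}(1)$ singular points. This proves (1) and (2).

### 4.4. Separating the components

The integer $\log_2x_k$ is a power of two, say $2^u$. So $M$ is a product of $u$ pairwise coprime Fermat numbers, and has at least $2^u\ge\operatorname{tow}_k(1)$ divisors.

The numbers $\chi(\omega^{[m]})$ are locally constant on the KSBA moduli space, since the reflexive powers are flat and commute with base change [K2]. On $X_e$ they equal $h^0(mK_{X_e})$ for $m\ge2$, by Kawamata–Viehweg vanishing. So it suffices to separate the $X_e$ by their plurigenera.

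The space $H^0(mK_{X_e})$ consists of the sections of $m(K_Z+B)$ with valuation at least $m$ at every extracted $w$. Let $e<e'$ be divisors of $M$, with corresponding integers $N_1<N_1'\le N_2'<N_2$. Take $m=N_1+1$.

At a node of type $U(N)$ with $N\ge m$, the excluded monomials are the $x^i$ and $y^i$ with $i<m$. These do not depend on $N$. For $N=m-1$, the monomial $xy$ is excluded as well. Hence
$$H^0(mK_{X_e})\subseteq H^0(mK_{X_{e'}}).$$

Let $D$ be a general member of the free system $|mK_Z+(m-1)F_1|$. The divisor $F_1+m(B-F_1)+D$ belongs to $|m(K_Z+B)|$ and has local equation $xy$ at the nodes of $F_1$. It gives a section in the second space but not in the first. This proves (3). ∎

**Remark.** Omitting the closing fibres gives a volume that exceeds an integer by $16/M$. So the gap $1/\Theta$ in Theorem A must also be of inverse tower size.

## 5. Proof of Theorem C

Let $X$ be locally smoothable. We return to the notation of Section 2.

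### 5.1. Farey intervals and special points

For nonnegative rationals $p,q$, not both zero, let $s(p,q)$ be the number of steps the subtractive Euclidean algorithm takes to make one entry zero. Thus $s(0,q)=0$ and $s(q,q)=1$.

If $q>0$ and $p_0$ is the remainder of $p$ modulo $q$, then $s(p,q)=\lfloor p/q\rfloor+s(p_0,q)$. Also $s(p_0,q)=s(q-p_0,q)$ when $p_0\ne0$. Hence, for $p,p'\ge0$ and $c\in\mathbb Z$,
$$p+p'=cq\quad\Longrightarrow\quad s(p,q)\le s(p',q)+c,\ \text{ and }\ s(p,q)\le c\text{ if }p/q\in\mathbb Z.\tag{5.1}$$

A *Farey interval* is an interval $I=[p/b,\,p'/a]\subseteq[0,1]$ with $p'b-pa=1$. For a rational $t\in I$, put
$$\operatorname{dep}_I(t)=s(bt-p,\;p'-at).$$
This is the number of mediant insertions in $I$ needed to reach $t$. We omit the subscript when $I=[0,1]$.

Let $D(t,t')$ be the least number of Farey intervals in a subdivision of $[t,t']$. Every Farey subdivision of $[0,1]$ arises by mediant insertions. We therefore have
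$$D(t,t')\le\operatorname{dep}_I(t)+\operatorname{dep}_I(t')+1\quad(t,t'\in I),\qquad \operatorname{dep}(t)<D(0,t)+D(t,1).\tag{5.2}$$

We use the following consequences of the classification in [KSB, §§3–5]. Every quotient singularity of $X$ is Du Val or of type (T). Over every non-special point, $12(K_{\bar X}+\Delta)$ is Cartier.

A point of type (T) has one exceptional chain, and its *ends* are the two end curves. A point of type (O) has two chains, each attached to $\Delta$, and its *ends* are the curves farthest from $\Delta$. The toric description of these germs and Wahl's algorithm (see [FRU, §2]) give the following standard facts.

- The ends have log discrepancies $t$ and $1-t$, where $t$ has denominator $r$.
- All log discrepancies in a chain are positive multiples of $1/r$. The value $1/r$ occurs in every chain, and occurs exactly $d$ times in type (T).
- We have $\ell(x)=\operatorname{dep}(t)+d-1$ in type (T), and $\ell(x)=\operatorname{dep}(t)+1$ in type (O). In particular $r\le2^{\operatorname{dep}(t)}\le2^{\ell(x)}$.

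### 5.2. Bridges and tails

**Lemma 5.1.** *At most one element of $S$ lies over each node of $B$.*

*Proof.* Otherwise take consecutive elements $(a,b)$ and $(a',b')$. By Proposition 2.3(3), we may assume $a>a'$ and $b<b'$. The cone they span describes a germ of $\bar X\setminus\Delta$.

Put $l=\gcd(a-a',b'-b)$. This germ is a cyclic quotient of order $rl$, where $r$ is its index, and
$$rl=a(b'-b)+b(a-a')>l^2 .$$
But for a smooth, Du Val or (T) point, $r^2$ divides the order. So $r$ divides $l$, a contradiction. ∎

Call the curves in $S$ *bridges*. There are at most $n$ of them. By Proposition 2.3(1), each is the unique $(-1)$-curve in its fibre of $g$.

Orient a bridge $E=E_w$, with $w=(a,b)$, from the branch $e(E)$ with ray $(1,0)$ to the other branch. The rest of the fibre consists of two chains: the *rear tail*, on the side of $e(E)$, and the *front tail*. Both are $f$-exceptional. The rear tail is empty exactly when $b=1$, and the front tail exactly when $a=1$.

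Let $u$ and $u'$ be the rays adjacent to $w$ at the rear and at the front. Then $w=u+u'$. Put
$$t^-(E)=\psi(u),\qquad t^+(E)=1-\psi(u').$$
We have
$$t^+(E)-t^-(E)=P\cdot E>0.\tag{5.3}$$

Write $u=(p',p)$, so that $p'b-pa=1$. Let $\lambda_t$ be the linear form with $\lambda_t(w)=1$ and $\lambda_t(u)=t$. Then
$$\lambda_t(1,0)=bt-p,\qquad\lambda_t(0,1)=p'-at .$$
The function $\psi\ge0$ equals $\lambda_{t^-}$ on the rear cone and $\lambda_{t^+}$ on the front cone. So both $t^-$ and $t^+$ lie in the Farey interval
$$I_E=[p/b,\;p'/a],$$
and $\lambda_{t^-}(0,1)>0$. Reversing the orientation replaces $t^\pm$ by $1-t^\mp$ and $I_E$ by $1-I_E$.

Call an oriented bridge *pendant* if $b=1$, and write $a(E)=a$. In that case $I_E=[0,1/a]$ and $t^-(E)=\alpha_{e(E)}$.

Now let $x$ be a special point. Its *core curves* are the curves over $x$ that are not $g$-exceptional. They are components of $B$. A nonempty tail meets the rest of $B_Y$ only at its branch. So a tail over $x$ is a terminal segment of a chain, and its curve adjacent to the bridge is an end of $x$.

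For a core curve $e$, with $e_Z$ its image in $Z$, define
$$c_e=-e_Z^2+\sum_{E\text{ pendant},\ e(E)=e}a(E),\qquad\qquad \gamma_x=\sum_{e\text{ core curve of }x}c_e .$$

**Lemma 5.2.** *Every $c_e$ is positive, and the following hold.*

1. *In type (T), $d\le n$.*
2. *If the rear tail of $E$ is nonempty and lies over $x$, then $\operatorname{dep}_{I_E}(t^-(E))\le\gamma_x$.*
3. *If an end $e$ of $x$ is a core curve, then $\alpha_e\ge1/c_e$ and $\operatorname{dep}(\alpha_e)<\gamma_x$.*

*Proof.* Consider one chain over $x$. If it has no core curve, it is a tail attached to $\Delta$. Then $\lambda_{t^-}(1,0)=0$, and the depth in (2) is zero.

Otherwise let $e_1,\dots,e_l$ be its core curves in order, and put $\beta_i=\alpha_{e_i}$. A tail curve with ray $(i,j)$, in a tail attached to the core curve $e$, has log discrepancy
$$i\alpha_e+j\lambda_{t^-}(0,1)>\alpha_e.$$
So all curves of the chain with log discrepancy $1/r$ are core curves. This proves (1), and shows that $\beta_j=1/r$ for some $j$.

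Define $\beta_0$ according to what lies beyond $e_1$ in $B_Y$. Put $\beta_0=1$ if there is nothing, $\beta_0=0$ if there is a component of $\Delta$, and $\beta_0=\lambda_{t^-}(0,1)$ if there is the rear tail of a bridge. Define $\beta_{l+1}$ in the same way. We claim that
$$\beta_{i-1}+\beta_{i+1}=c_{e_i}\beta_i\qquad(1\le i\le l).\tag{5.4}$$

Indeed, $P\cdot e_i=0$ says that $(-e_i^2)_Y\,\beta_i$ is the sum of the log discrepancies of the two neighbours of $e_i$ in $B_Y$, where a missing neighbour counts as $1$. A pendant bridge leaving $e_i$ lowers $e_i^2$ by $a(E)$. For a nonempty tail, the first curve has a ray $(m,1)$. That node lowers $e_i^2$ by $m$, and the first curve has log discrepancy $m\beta_i+\lambda_{t^-}(0,1)$. Cancelling the terms $m\beta_i$ gives (5.4).

All the $\beta_i$ are nonnegative multiples of $1/r$, and at most one is zero. Hence $c_{e_i}>0$. Applying (5.1) along the chain up to $\beta_j=1/r$ gives
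$$s(\beta_0,\beta_1)\le c_{e_1}+\dots+c_{e_j}\le\gamma_x.$$
When there is a tail at $e_1$, this is (2). When $\beta_0=1$, it gives $\operatorname{dep}(\beta_1)+1\le\gamma_x$, while (5.4) gives $c_{e_1}\beta_1\ge1$. This proves (3). ∎

### 5.3. Paths

Form a graph whose vertices are the special points and the bridges. Each nonempty tail over a special point gives an edge joining that point to the bridge of the tail. Every vertex has degree at most two.

Traverse a connected component in one direction. Each special point $x$ then has an entry end and an exit end. Let $t(x)$ be the log discrepancy of the exit end. It equals $t^+$ of the preceding bridge and $t^-$ of the following bridge, when these exist.

By (5.3), $t$ increases strictly across each bridge. Therefore **every component is a path**. An oriented path finishes in one of three ways:

- (a) at a special point whose exit end is a core curve;
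- (b) at a bridge with $a=1$;
- (c) at a bridge whose front tail lies over a non-special point, so that $t^+\in\frac1{12}\mathbb Z$.

**Lemma 5.3.** *On every path, $\sum_x\gamma_x\le76n$.*

*Proof.* A pendant bridge $E$ is the first vertex of an oriented path. Let $k(E)$ be the number of bridges on that path. If the path finishes as in (a), let $\varphi(E)$ be the final core curve. Otherwise leave $\varphi(E)$ undefined.

The partial map $\varphi$ is injective, since one recovers $E$ by following the path backwards. By monotonicity of $t$,
$$\alpha_{\varphi(E)}>\alpha_{e(E)}.\tag{5.5}$$

We have $1/t^+(E)\ge a(E)$. Each later bridge on the path has $b\ge2$, so its Farey interval has nonzero left endpoint. Such an interval contains no unit fraction in its interior. Thus $1/t$ drops by at most $1$ across each later bridge, and the final value of $1/t$ is at least $a(E)-k(E)+1$.

This final value is at most $c_{\varphi(E)}$ in case (a), by Lemma 5.2(3). It is at most $12$ in case (c). In case (b) it is at most $2$, unless the last bridge is $E$ itself, when $a(E)=1$.

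Call a pendant bridge $E'$ a *child* of $E$ if $e(E')=\varphi(E)$. We have shown that
$$a(E)\le m(E)+\sum_{E'\text{ child of }E}a(E'),\qquad m(E):=k(E)+11+\max\big(0,-\varphi(E)_Z^2\big).$$
The last term of $m(E)$ is omitted if $\varphi(E)$ is undefined.

By the injectivity of $\varphi$ and (5.5), the child relation defines a forest. There are at most $2n$ oriented bridges, and each lies on exactly one oriented path. So
$$\sum_Em(E)\le2n+22n+n=25n .$$
Sum the preceding inequality over descendants. For any family of pendant bridges in which none is a descendant of another, we get $\sum a(E)\le25n$.

Now fix a path. At most two of its core curves, namely its two extreme ends, are values of $\varphi$. The pendant bridges leaving its core curves therefore fall into at most three families: roots of the forest, and the children of each of at most two bridges. Each family has $\sum a(E)\le25n$. The terms $-e_Z^2$ contribute at most $n$ more. ∎

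### 5.4. Conclusion

Let $x_1,\dots,x_m$ be the special points of an oriented path, so that $m\le n+1$. Put $t_i=t(x_i)$. Lemma 5.2(2), applied in both orientations, and (5.2) give
$$D(t_i,t_{i+1})\le\gamma_{x_i}+\gamma_{x_{i+1}}+1 .$$

We also have $D(t_m,1)\le\gamma_{x_m}+12$. In case (a), this follows from Lemma 5.2(3). In cases (b) and (c), the last bridge has $a\le12$. For (c), this is because every fraction in $(p/b,\,p'/a]$ has denominator at least $a$. Then $D(t_m,p'/a)\le\gamma_{x_m}+1$ and $D(p'/a,1)\le11$.

By symmetry, $D(0,t_1)\le\gamma_{x_1}+12$. So (5.2) and Lemma 5.3 give
$$\operatorname{dep}(t_i)<2\sum_j\gamma_{x_j}+(m-1)+24\le153n+24 .$$
With Lemma 5.2(1), we conclude that every special point satisfies
$$\ell(x)\le155n\le2\cdot10^{11}(K_X^2+1).$$

Each special point contains the image of a core curve or of a tail, so there are at most $3n$ special points. The divisor $JP$ is integral for $J=12\prod_xr(x)$. By Lemma 2.4,
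$$I(X)\le48\cdot2^{465n^2}\le2^{10^{21}(K_X^2+1)^2}.\qquad∎$$
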